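\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Global and local Calder\'on--Zygmund theory for the parabolic $p$-Laplacian system: the full range $1<p\le q<\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the solution of the parabolic $p$-Laplacian system
$$
u_t-\dv(a(x,t)|\nabla u|^{p-2}\nabla u)=\dv(|F|^{p-2}F)\quad\text{in }\Omega\times(0,T)
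$$
with zero Cauchy--Dirichlet data satisfies
$$
\|\nabla u\|_{L^q}\le C\|F\|_{L^q}\qquad\text{for all }1<p\le q<\infty,
$$
with $C$ independent of $T$. Here $a$ has small BMO norm in $x$ and $\Omega\subset\R^n$ is Reifenberg flat. For $p\le\frac{2n}{n+2}$, Chen, Nguyen and Zhao had obtained $L^q$ bounds when $q>\frac{n(2-p)}2$. For local solutions in this range of $p$, we show that $F\in L^q$ implies $\nabla u\in L^q_{loc}$ if $u\in L^r$ with $r=\min\{2q,n(2-p)\}/p$, and that this exponent is optimal. For $q$ close to $p$, on either side, our estimates hold with merely measurable coefficients.
\end{abstract}

\section{Introduction and main results}

We study the gradient of solutions to the system
\begin{equation}\label{e1}
\left\{\begin{array}{ll}
u_t-\dv(a(x,t)|\nabla u|^{p-2}\nabla u)=\dv(|F|^{p-2}F)&\text{in }\Omega_T,\\
u=0&\text{on }\partial_p\Omega_T.
\end{array}\right.
\end{equation}
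Here $1<p<\infty$, $\Omega\subset\R^n$ is a bounded open set, $n\ge2$, and $\partial_p\Omega_T$ is the parabolic boundary of $\Omega_T=\Omega\times(0,T)$. The datum $F$ belongs to $L^p(\Omega_T,\R^{N\times n})$, $N\ge1$, and the coefficient is measurable, with
\begin{equation}\label{cona}
0<c_a\le a(x,t)\le C_a\qquad\text{in }\R^{n+1}.
\end{equation}
A weak solution is a map $u\in C([0,T];L^2(\Omega,\R^N))\cap L^p(0,T;W^{1,p}_0(\Omega,\R^N))$ with $u(\cdot,0)=0$ which satisfies the system in the sense of distributions. It exists and is unique. The Calder\'on--Zygmund problem asks whether
\begin{equation}\label{cz}
F\in L^q(\Omega_T)\ \Rightarrow\ \nabla u\in L^q(\Omega_T)\qquad\text{for every }q\in[p,\infty).
\end{equation}

Let us review what is known. In the elliptic case the answer is positive for all $p>1$, by the work of Iwaniec \cite{Iwa} and of DiBenedetto and Manfredi \cite{DM}. Caffarelli and Peral \cite{CP} introduced an approach by approximation, which Byun and Wang \cite{BW} carried over to Reifenberg flat domains. For parabolic systems with $p>\frac{2n}{n+2}$, Kinnunen and Lewis \cite{KL1,KL2} treated exponents close to $p$, and Acerbi and Mingione \cite{AM} proved the local form of \eqref{cz} for all $q$. Global versions are in \cite{Bo,BK,BOR}, and non-divergence data are studied in \cite{ABDM}, under the same restriction on $p$.

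Below the exponent $\frac{2n}{n+2}$, the local form of \eqref{cz} is false: the homogeneous equation has the weak solution $c(T-t)^{\frac1{2-p}}|x|^{-\frac p{2-p}}$. Bounded solutions of the homogeneous system still have H\"older continuous gradient \cite{Choe,DB,BDGLS}. We know of two integrability results for $1<p\le\frac{2n}{n+2}$. Chen, Nguyen and Zhao \cite{CNZ} proved, for $C^2$ domains and coefficients with small BMO norm, that
\begin{equation}\label{cnz}
\int_{\Omega_T}|\nabla u|^q\le C\int_{\Omega_T}|F|^q+C\Big(\int_{\Omega_T}|F|^p\Big)^{\frac{2-p+q}2}\qquad\text{if }q>\frac{n(2-p)}2,
\end{equation}
with $C$ depending on $T$. More recently, B\"ogelein, Duzaar, Gianazza and Liao \cite{BDGL} considered local solutions of quasi-diagonal systems with measurable coefficients. They obtained $\nabla u\in L^{p+\eps}_{loc}$ for some $\eps>0$, assuming $u\in L^r_{loc}$ with $r>\frac{n(2-p)}p$ and $F\in L^s_{loc}$ with $s>n+p$.

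In this paper we prove \eqref{cz} for all $p>1$, with a linear estimate. This includes the range $p<q\le\frac{n(2-p)}2$ left open by \eqref{cnz}. We also determine how much integrability of $u$ is needed for the local statement.

We fix some notation. Constants may always depend on $n,N,p,c_a,C_a$, and we do not display this dependence. We write $p'=\frac p{p-1}$. For $z_0=(x_0,t_0)$ we set
$$
Q_{R,S}(z_0)=B_R(x_0)\times(t_0-S,t_0+S),\qquad Q_r(z_0)=Q_{r,r^2}(z_0),
$$
and we often omit the center. The sets $Q_r$ are the balls of the parabolic distance $\max\{|x-y|,|t-s|^{1/2}\}$. With $(f)_E$ the mean value of $f$ on $E$, put
$$
[a]_R=\operatorname*{ess\,sup}_{t}\ \sup_{x\in\Omega,\ 0<r\le R}\fint_{B_r(x)}|a(y,t)-(a(t))_{B_r(x)}|\,dy.
$$
For $0<\delta\le\frac14$, an open set $\Omega$ is \emph{$(\delta,R)$-flat} (in the sense of Reifenberg) if for all $y\in\partial\Omega$ and $0<r\le R$ there is a unit vector $e$ such that
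$$
B_r(y)\cap\{(x-y)\cdot e>\delta r\}\subset B_r(y)\cap\Omega\subset\{(x-y)\cdot e>-\delta r\}.
$$
A bounded $C^1$ domain has this property for every $\delta$, provided $R$ is small.

We extend $u$ and $F$ by zero outside $\Omega$. Given a cylinder $Q=B\times I$ and $F\in L^p(Q)$, we call $u\in C(\bar I;L^2(B))\cap L^p(I;W^{1,p}(B))$ a \emph{local solution in $Q$} if it solves the system in $(\Omega\cap B)\times I$ and $\eta u\in L^p(I;W_0^{1,p}(\Omega\cap B))$ for all $\eta\in C_c^\infty(B)$. In local statements $\Omega$ may be unbounded. The choice $\Omega=\R^n$ gives the interior case.

Our first result says that the Caccioppoli inequality holds in every $L^q$, on cylinders of any shape.

\begin{theorem}\label{thm0}
Let $1<p\le q<\infty$. There exist $\delta_0=\delta_0(q)>0$ and $C=C(q)$ with the following property. If $R,S>0$, $\Omega$ is $(\delta_0,R)$-flat and $[a]_R\le\delta_0$, then every local solution in $Q_{2R,2S}$ satisfies
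\begin{equation}\label{local}
\int_{Q_{R,S}}|\nabla u|^q\le C\int_{Q_{2R,2S}}\Big(|F|^p+\frac{|u|^p}{R^p}+\frac{|u|^2}S\Big)^{\frac qp}.
\end{equation}
\end{theorem}

The global estimate is a consequence.

\begin{theorem}\label{thm1}
Let $1<p\le q<\infty$ and let $\delta_0$ be as in Theorem \ref{thm0}. Assume that $\Omega$ is bounded and $(\delta_0,R_0)$-flat and that $[a]_{R_0}\le\delta_0$, for some $R_0>0$. Then the weak solution of \eqref{e1} satisfies
$$
\|\nabla u\|_{L^q(\Omega_T)}\le C(q)\Big(1+\frac{\diam\Omega}{R_0}\Big)\|F\|_{L^q(\Omega_T)}.
$$
\end{theorem}

Next we give the exact condition for local solutions.

\begin{theorem}\label{thm2}
Let $1<p\le\frac{2n}{n+2}$, $p<q<\infty$ and
$$
r=\min\Big\{\frac{2q}p,\ \frac{n(2-p)}p\Big\}.
$$
(1) In the setting of Theorem \ref{thm0}, if $F\in L^q(Q_{2R,2S})$ and $u\in L^r(Q_{2R,2S})$, then $\nabla u\in L^q_{loc}(Q_{2R,2S})$.\\
(2) If $p<\frac{2n}{n+2}$, the scalar equation $u_t=\dv(|\nabla u|^{p-2}\nabla u)$ has a weak solution in a cylinder $Q$ such that $u\in L^s(Q)$ for all $s<r$, but $\nabla u\notin L^q_{loc}(Q)$.
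\end{theorem}

\begin{remark}
If $p=\frac{2n}{n+2}$, then $r=2$ and the assumption on $u$ holds automatically. So the local implication of \cite{AM} remains true at the critical exponent.
\end{remark}

For $q$ close to $p$ no smallness is needed, and $q$ may lie below $p$.

\begin{theorem}\label{thm3}
Let $1<p<\infty$ and let $a$ satisfy only \eqref{cona}. Assume that for some $\gamma>0$
\begin{equation}\label{thick}
|B_r(y)\setminus\Omega|\ge\gamma|B_r(y)|\qquad\text{for all }y\in\partial\Omega,\ r>0.
\end{equation}
There exist $\eps_0=\eps_0(\gamma)>0$ and $C=C(\gamma)$ such that \eqref{local} holds for all local solutions whenever $|q-p|\le\eps_0$. For these $q$ and bounded $\Omega$, the weak solution of \eqref{e1} satisfies $\|\nabla u\|_{L^q(\Omega_T)}\le C\|F\|_{L^q(\Omega_T)}$.

Estimate \eqref{local} remains true for these $q$ if $a|\nabla u|^{p-2}\nabla u$ is replaced by a Carath\'eodory field $\mathcal A(x,t,u,\nabla u)$ with $\mathcal A(x,t,u,\xi):\xi\ge c_a|\xi|^p$ and $|\mathcal A(x,t,u,\xi)|\le C_a|\xi|^{p-1}$.
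\end{theorem}

\begin{remark}
For $p<2$, the gradient is therefore locally integrable to a power larger than $p$ as soon as $u\in L^{2+\eps}_{loc}$ and $F\in L^{p+\eps}_{loc}$ for some $\eps>0$. For data in divergence form, this weakens both integrability assumptions of \cite{BDGL} and removes the quasi-diagonal structure.
\end{remark}

\begin{remark}
Bounded flat domains satisfy \eqref{thick}, so the global estimate holds for all finite $q\ge p-\eps_0$. It does not extend to all $q>\max\{1,p-1\}$. Indeed, let $p\ne2$ and let $q>\max\{1,p-1\}$ be close to this bound. Schikorra \cite{Sch}, building on \cite{CT}, found Lipschitz functions $U$ on the unit disc with zero boundary values, and bounded fields $f$, such that $\dv(|\nabla U|^{p-2}\nabla U)=\dv f$ and $\int|\nabla U|^q/\int|f|^{q/(p-1)}$ is arbitrarily large. The function $\min\{t,1\}U$ solves \eqref{e1} with $a=1$ and a bounded $F$ satisfying $|F|^{p-1}=|f|$ for $t>1$. Letting $T\to\infty$ shows that the estimate fails. We do not determine the least admissible exponent below $p$; the same question for elliptic equations is raised in \cite{Sch}.
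\end{remark}

Here is an outline of the proof of Theorem \ref{thm0}. We use the exit time argument of \cite{AM}. For small $p$, the difficulty is that a bound for the mean of $|\nabla u|^p$ on one cylinder gives no control of the oscillation of $u$. To get around this, we associate with each level $\lambda$ a bounded solution $v$, by truncating both $F$ and the boundary values. This is in the spirit of Marcinkiewicz interpolation, and the error lives where $F$ or $u$ is large (Proposition \ref{prop2}). The exit time controls the mean of $|\nabla v|^p$ on \emph{all} larger cylinders. We use this to carry the oscillation bound down from one scale to the next, with no loss in the constant (Lemma \ref{decay}). Supremum bounds also enter the gradient estimates of \cite{BDGL}, in a different way. Theorem \ref{thm3} rests instead on the parabolic Lipschitz truncation of \cite{KL2}; see also \cite{DSSV}, and \cite{Le,Schi} for the use of Lipschitz truncation in elliptic higher integrability.

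Sections 2, 3, 4 and 5 contain the proofs of Theorems \ref{thm0}, \ref{thm1}, \ref{thm2} and \ref{thm3}, respectively.

\section{Proof of Theorem \ref{thm0}}

Write $A(\xi)=|\xi|^{p-2}\xi$, and recall that
$$
\D(\xi,\xi'):=(A(\xi)-A(\xi')):(\xi-\xi')\ge c(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2.
$$
If $|\xi-\xi'|\ge\vartheta|\xi|$, then $|\xi|+|\xi'|$ is comparable to $|\xi-\xi'|$. Hence, for $\vartheta,k>0$,
\begin{align}
|\xi-\xi'|^p&\le\vartheta^p|\xi|^p+C(\vartheta)\D(\xi,\xi'),\label{alg1}\\
|\xi|^p\one_{\{|\xi|>2k\}}&\le2^p|\xi'|^p\one_{\{|\xi'|>k\}}+C\D(\xi,\xi').\label{alg2}
\end{align}
For \eqref{alg2}, distinguish the cases $|\xi'|\ge|\xi|/2$ and $|\xi'|<|\xi|/2$.

For $\lambda,\rho>0$, the map
\begin{equation}\label{scale}
\tilde u(x,t)=\frac{u(x_1+\rho x,\,t_1+\lambda^{2-p}\rho^2t)}{\lambda\rho}
\end{equation}
solves a system of the same form. Under this scaling $\nabla u$ and $F$ are divided by $\lambda$, and the radii in the flatness and BMO conditions are divided by $\rho$.

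\subsection{Energy estimates}

In this subsection $\Omega$ is any open set and $a$ satisfies only \eqref{cona}.

\begin{lemma}\label{energy}
Let $\psi:[0,\infty)\to[0,\infty)$ be nondecreasing, Lipschitz, piecewise $C^1$ and constant near infinity. Put $W(\tau)=\int_0^\tau s\psi(s)^{p'}ds$. Let $u$ be a local solution in $Q$ and let $\zeta\in C_c^1(Q)$, $0\le\zeta\le1$. Then, with $W,\psi,\psi'$ evaluated at $|u|$,
$$
\sup_t\int\zeta^pW\,dx+\int\zeta^p\psi^{p'}|\nabla u|^p\le C\int\psi^{p'}\big(|u|^2|\zeta_t|+|u|^p|\nabla\zeta|^p\big)+C\int\zeta^p(\psi+|u|\psi')^{p'}|F|^p.
$$
The same holds with $\zeta\equiv1$ for the solution of a Cauchy--Dirichlet problem with data $g$, if $g=0$ or if $\psi=0$ on $[0,\|g\|_\infty]$.
\end{lemma}

\begin{proof}
The map $y\mapsto\psi(|y|)^{p'}y$ is Lipschitz and is the gradient of $W(|y|)$. Using Steklov averages, we may thus test the system with $\zeta^p\psi^{p'}u$. We have $W\le\psi^{p'}|u|^2$ and
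$$
A(\nabla u):\nabla(\psi^{p'}u)\ge\psi^{p'}|\nabla u|^p,\qquad|\nabla(\psi^{p'}u)|\le p'(\psi+|u|\psi')\,\psi^{p'/p}|\nabla u|.
$$
The estimate follows by Young's inequality. In the last case of the statement, $\psi^{p'}u$ vanishes on the lateral boundary and $W$ vanishes at the initial time, so no cutoff is needed.
\end{proof}

\begin{lemma}\label{dg}
Let $k,M,r>0$.\\
(1) There is $\nu=\nu(k,M,r)>0$ with the following property. If $v$ is a local solution in $Q_{2r}$ with $|v|\le M$, $|F|\le1$ and $|Q_{2r}\cap\{|v|>k\}|\le\nu$, then $|v|\le2k$ in $Q_r$.\\
(2) There is $\nu=\nu(k)>0$ with the following property. If $v$ solves the system in $(\Omega\cap B_3)\times(-9,9)$ with Cauchy--Dirichlet data bounded by $k$ and with $|F|\le\nu$, then $|v|\le2k$.
\end{lemma}

\begin{proof}
Let $k_j=(2-2^{-j})k$ and $k_j'=(k_j+k_{j+1})/2$. Let $\psi_j$ rise linearly from $0$ to $1$ on $[k_j,k_j']$, and let $\chi_j$ do the same on $[k_j',k_{j+1}]$; both are continued as constants.

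For (1), let $r_j=(1+2^{-j})r$ and $Y_j=|Q_{r_j}\cap\{|v|>k_j\}|$. Let $\zeta_j$ be a standard cutoff between $Q_{r_{j+1}}$ and $Q_{r_j}$, and set $f=\zeta_j\chi_j(|v|)$. Where $|v|\ge k_j'$ we have $\psi_j=1$ and $W\ge c\,2^{-j}k^2$. So Lemma \ref{energy} gives
$$
\sup_t\int f^p\,dx+\int|\nabla f|^p\le C^{j+1}Y_j,
$$
with $C=C(k,M,r)$. By the parabolic Sobolev inequality \cite[Ch.~I, Prop.~3.1]{DB},
$$
Y_{j+1}\le\int f^{\frac{p(n+p)}n}\le C\Big(\sup_t\int f^p\,dx\Big)^{\frac pn}\int|\nabla f|^p\le C\big(C^{j+1}Y_j\big)^{1+\frac pn}.
$$
Hence $Y_j\to0$ if $Y_0$ is small, by \cite[Ch.~I, Lemma 4.1]{DB}.

For (2), take $\zeta_j\equiv1$ and $Y_j=|\{|v|>k_j\}|$. The same steps give $Y_{j+1}\le C(C^{j+1}\nu^pY_j)^{1+p/n}$ with $C=C(k)$. Since $Y_0\le|Q_3|$, we get $Y_j\to0$ if $\nu$ is small.
\end{proof}

\subsection{Estimates for bounded solutions}

The only regularity theorem that we use is the following special case of \cite[Theorem 1.1]{BDGLS}. It is valid for all $p>1$ and $N\ge1$.

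\begin{lemma}\label{c1a}
There is $\alpha\in(0,1)$, and for each $M>0$ a constant $L(M)\ge1$, such that the following holds. Let $\bar a(t)$ be measurable with $c_a\le\bar a\le C_a$. If $w$ is a weak solution of
\begin{equation}\label{e2}
w_t=\dv(\bar a(t)A(\nabla w))\quad\text{in }Q_{3/4}
\end{equation}
with $|w|\le M$, then for all $z,z'\in Q_{1/2}$
$$
|\nabla w(z)|\le L(M),\qquad|\nabla w(z)-\nabla w(z')|\le L(M)\dist(z,z')^\alpha.
$$
\end{lemma}

We treat interior and boundary points together. Let $\mathcal S(\delta)$ be the set of all local solutions in $Q_1=Q_1(0)$ corresponding to some $\Omega,a,F$ with $0\in\Omega$ and
\begin{equation}\label{small}
\Omega\text{ is }(\delta,2)\text{-flat},\qquad[a]_1\le\delta,\qquad|F|\le\delta.
\end{equation}
Suppose that $v\in\mathcal S(\delta)$ and $\osc_{Q_1}v\le M$, where $\osc$ is the diameter of the essential range. If $B_1\not\subset\Omega$, then $v$ vanishes on a set of positive measure, so $|v|\le M$. If $B_1\subset\Omega$, we may subtract a constant to obtain $|v|\le M$. We use this normalization without further mention.

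\begin{lemma}\label{compact}
Let $v_j\in\mathcal S(\delta_j)$ with $\delta_j\to0$ and $|v_j|\le M$. After passing to a subsequence, there are a set $\Pi$ with $0\in\overline\Pi$, which is $\R^n$ or an open half-space, and a solution $w$ of a system \eqref{e2}, with $|w|\le M$ and $w=0$ on $\partial\Pi$, such that
$$
v_j\to\one_\Pi w,\qquad\nabla v_j\to\one_\Pi\nabla w\qquad\text{in }L^p(Q_{3/4}).
$$
Moreover, each compact subset of $B_1\cap\Pi$ lies in $\Omega_j$ for large $j$.
\end{lemma}

\begin{proof}
If $B_1\subset\Omega_j$ for infinitely many $j$, take $\Pi=\R^n$. Otherwise choose $y_j\in B_1\cap\partial\Omega_j$, and let $e_j$ be the unit vector given by flatness in $B_2(y_j)\supset B_1$. We may assume that $y_j\to y$ and $e_j\to e$, and we set $\Pi=\{(x-y)\cdot e>0\}$. Compact subsets of $B_1\cap\Pi$ eventually lie in $\Omega_j$, and compact subsets of $B_1\setminus\overline\Pi$ eventually lie outside $\Omega_j$. In particular $0\in\overline\Pi$.

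Put $\sigma_j=a_jA(\nabla v_j)+A(F_j)$ and $\bar a_j(t)=(a_j(t))_{B_1}$, so that $a_j-\bar a_j\to0$ in $L^1(Q_1)$. By Lemma \ref{energy} with $\psi=1$, the gradients $\nabla v_j$ are bounded in $L^p_{loc}(Q_1)$. We apply the Aubin--Lions lemma on balls compactly contained in $B_1\cap\Pi$ and use $|v_j|\le M$. Along a subsequence we obtain $v_j\to v$ in $L^s(Q_1)$ for all $s<\infty$, and
$$
\nabla v_j\rightharpoonup\nabla v\ \text{ in }L^p_{loc},\qquad\sigma_j\rightharpoonup\sigma\ \text{ in }L^{p'}_{loc},\qquad\bar a_j\overset*\rightharpoonup\bar a\ \text{ in }L^\infty.
$$
The limit satisfies $v_t=\dv\sigma$ in $(B_1\cap\Pi)\times(-1,1)$. It vanishes outside $\Pi$, so it has zero trace on $\partial\Pi$.

Let $0\le\zeta\in C_c^\infty(Q_1)$. Testing the respective systems with $\zeta v_j$ and $\zeta v$ gives
\begin{align*}
\int\zeta\sigma_j:\nabla v_j&=\int\Big(\tfrac12|v_j|^2\zeta_t-\sigma_j:(v_j\otimes\nabla\zeta)\Big)\\
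&\longrightarrow\int\Big(\tfrac12|v|^2\zeta_t-\sigma:(v\otimes\nabla\zeta)\Big)=\int\zeta\sigma:\nabla v.
\end{align*}
Thus $\int\zeta\sigma_j:\nabla(v_j-v)\to0$. We also have $\int\zeta a_jA(\nabla v):\nabla(v_j-v)\to0$. Indeed, $(a_j-\bar a_j)A(\nabla v)\to0$ in $L^{p'}_{loc}$ by dominated convergence, and $\bar a_j\nabla(v_j-v)=\nabla(\bar a_j(v_j-v))\rightharpoonup0$ in $L^p_{loc}$. Since $F_j\to0$ uniformly, subtracting gives $\int\zeta\D(\nabla v,\nabla v_j)\to0$.

By \eqref{alg1}, $\nabla v_j\to\nabla v$ in $L^p_{loc}(Q_1)$, and therefore $\sigma=\bar aA(\nabla v)$. If $\Pi=\R^n$, take $w=v$. Otherwise let $w$ be the odd reflection of $v|_\Pi$ across $\partial\Pi$. It is defined on all of $Q_1$ because $0\in\overline\Pi$, and it solves \eqref{e2} because $\bar a$ does not depend on $x$.
\end{proof}

The point of the next lemma is that the same constant $K$ appears in the hypothesis and in the conclusion.

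\begin{lemma}\label{decay}
There exist $K\ge1$, $\theta\in(0,\frac18]$ and $\delta_1>0$ such that for every $v\in\mathcal S(\delta_1)$
$$
\osc_{Q_1}v\le K\quad\text{and}\quad\fint_{Q_\theta}|\nabla v|^p\le1\qquad\Rightarrow\qquad\osc_{Q_\theta}v\le K\theta.
$$
\end{lemma}

\begin{proof}
Suppose that $w$ solves \eqref{e2} and $|\nabla w|\le3$ in $Q_{4\theta}$ for some $\theta\le\frac18$. Testing with a bump function on $B_{4\theta}$ shows that the corresponding weighted mean of $w(\cdot,t)$ varies by at most $C\theta$ for $|t|<16\theta^2$. Hence
\begin{equation}\label{oscw}
\osc_{Q_{4\theta}}w\le C_0\theta,
\end{equation}
with $C_0\ge1$ independent of $\theta$. Set $K=8C_0$, and then fix $\theta\le\frac18$ with $L(K)(8\theta)^\alpha\le1$.

If no $\delta_1$ works, there are counterexamples $v_j\in\mathcal S(\delta_j)$ with $\delta_j\to0$ and $|v_j|\le K$. Let $\Pi$ and $w$ be given by Lemma \ref{compact}. We have $\fint_{Q_\theta}\one_\Pi|\nabla w|^p\le1$, and $\Pi$ contains at least half of $B_\theta$. So $|\nabla w|\le2$ at some point of $Q_\theta$. By Lemma \ref{c1a} and the choice of $\theta$, we get $|\nabla w|\le3$ in $Q_{4\theta}$, and \eqref{oscw} holds.

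If $B_{3\theta}\subset\Pi$, put $c=w(0,0)$; in this case $B_{2\theta}\subset\Omega_j$ for large $j$. Otherwise $\partial\Pi$ meets $B_{3\theta}$, so $w$ vanishes somewhere in $Q_{4\theta}$, and we put $c=0$. In both cases $|\one_\Pi w-c|\le C_0\theta$ in $Q_{2\theta}$, and $v_j-c$ is a local solution in $Q_{2\theta}$ for large $j$, bounded by $2K$. It follows that
$$
|Q_{2\theta}\cap\{|v_j-c|>2C_0\theta\}|\to0.
$$
By Lemma \ref{dg}(1), $|v_j-c|\le4C_0\theta$ in $Q_\theta$ for large $j$. Thus $\osc_{Q_\theta}v_j\le K\theta$, a contradiction.
\end{proof}

\begin{proposition}\label{prop1}
There exist $\Lambda\ge2$ and $\mu\in(0,\frac18)$, and for each $\eps>0$ a number $\delta=\delta(\eps)>0$, with the following property. If \eqref{small} holds and $v$ is a local solution in $Q_3$ with $|v|\le4\mu$, then
$$
\int_{Q_1\cap\{|\nabla v|>\Lambda\}}|\nabla v|^p\le\eps\int_{Q_2\cap\{|\nabla v|>1/2\}}|\nabla v|^p.
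$$
\end{proposition}

\begin{proof}
Let $\Lambda=2L(K/\theta)$. We claim that, if $\delta=\delta(\eps)$ is small,
\begin{equation}\label{tail}
\tilde v\in\mathcal S(\delta),\quad\osc_{Q_1}\tilde v\le K/\theta\qquad\Rightarrow\qquad\int_{Q_{1/2}\cap\{|\nabla\tilde v|>\Lambda\}}|\nabla\tilde v|^p\le\eps.
\end{equation}
Otherwise apply Lemma \ref{compact} to a sequence of counterexamples $v_j$. By Lemma \ref{c1a}, we have $|\nabla v_j|\le2|\nabla v_j-\one_\Pi\nabla w|$ on $Q_{1/2}\cap\{|\nabla v_j|>\Lambda\}$. So the integrals tend to zero, which is a contradiction.

We also require $\delta\le\min\{\delta_1,\mu\}$. Lemma \ref{energy} with $\psi=1$ gives $\int_{Q_2}|\nabla v|^p\le C(\mu^2+\mu^p)$. We fix $\mu$ so that this is less than $|Q_{1/10}|$.

Almost every $z\in Q_1$ with $|\nabla v(z)|>\Lambda$ lies in $\Omega\times\R$ and is a Lebesgue point of $|\nabla v|^p$. For such $z$ there is $r=r_z<\frac1{10}$ with
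\begin{equation}\label{exit}
\fint_{Q_r(z)}|\nabla v|^p=1,\qquad\fint_{Q_\rho(z)}|\nabla v|^p\le1\quad\text{for }r\le\rho\le1.
\end{equation}
We have $\osc_{Q_1(z)}v\le8\mu\le K$. Applying Lemma \ref{decay} repeatedly, after the scaling \eqref{scale} with $\lambda=1$, we find
$$
\osc_{Q_{\theta^i}(z)}v\le K\theta^i\qquad\text{as long as }\theta^i\ge r.
$$
Choosing $i$ with $\theta^{i+1}<10r\le\theta^i$ gives $\osc_{Q_{10r}(z)}v\le10rK/\theta$. So \eqref{tail} applies on $Q_{10r}(z)$ after scaling. The equality in \eqref{exit} gives $|Q_r|\le2\int_{Q_r(z)\cap\{|\nabla v|>1/2\}}|\nabla v|^p$. Hence
$$
\int_{Q_{5r}(z)\cap\{|\nabla v|>\Lambda\}}|\nabla v|^p\le\eps(10r)^{n+2}\le C\eps\int_{Q_r(z)\cap\{|\nabla v|>1/2\}}|\nabla v|^p.
$$
By Vitali's lemma there are countably many disjoint cylinders $Q_{r_z}(z)\subset Q_2$ such that the $Q_{5r_z}(z)$ cover $Q_1\cap\{|\nabla v|>\Lambda\}$ up to a null set. We sum over them and replace $\eps$ by $\eps/C$.
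\end{proof}

\subsection{Comparison estimates}

We now remove the bounds on the solution and on $F$.

\begin{proposition}\label{prop2}
For each $\eps\in(0,1)$ there is $\delta=\delta(\eps)>0$ with the following property. If $\Omega$ is $(\delta,2)$-flat, $[a]_1\le\delta$ and $u$ is a local solution in $Q_4$, then
$$
\int_{Q_1\cap\{|\nabla u|>2\Lambda\}}|\nabla u|^p\le C\eps X+C(\eps)Z,
$$
where
$$
X=\int_{Q_4\cap\{|\nabla u|>1/4\}}|\nabla u|^p,\qquad Z=\int_{Q_4\cap\{|u|>\mu\}}(|\nabla u|^p+|F|^p)+\int_{Q_4\cap\{|F|>\delta\}}|F|^p.
$$
\end{proposition}

\begin{proof}
Take $\delta$ as in Proposition \ref{prop1}, and smaller than the number $\nu(2\mu)$ of Lemma \ref{dg}(2). Fix $P\in C_c^\infty(\R^N,\R^N)$ with $|P|\le2\mu$ and $P(y)=y$ for $|y|\le\mu$. Put
$$
g=P(u),\qquad F_0=F\one_{\{|F|\le\delta\}},\qquad\sigma=aA(\nabla u)+A(F).
$$
Testing the system with $DP(u)^T\phi$, for smooth compactly supported $\phi$, we see that in $Q_4\cap(\Omega\times\R)$
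$$
g_t=\dv H+f,\qquad H=DP(u)\sigma,\qquad f=-\sum_{i=1}^nD^2P(u)[\partial_iu,\sigma_i].
$$
Note that $|\nabla g|\le C|\nabla u|$. Let $E=H-aA(\nabla g)-A(F_0)$. On $\{|u|\le\mu\}$ we have $\nabla g=\nabla u$, $f=0$ and $E=A(F)\one_{\{|F|>\delta\}}$. On $\{|u|>\mu\}$ we have $|f|+|E|^{p'}\le C(|\nabla u|^p+|F|^p)$. Hence
\begin{equation}\label{err}
\int_{Q_4}\big(|f|+|E|^{p'}+|E||\nabla g|\big)\le CZ+\int_{Q_4\cap\{|F|>\delta\}}|F|^{p-1}|\nabla u|\le\eps X+C(\eps)Z.
\end{equation}
In the last step we used Young's inequality where $|\nabla u|>\frac14$, and $|\nabla u|\le|F|/\delta$ elsewhere.

Denote mollification in time by a subscript $\kappa\in(0,1)$. Since $\partial_tg_\kappa$ is bounded, the theory of monotone operators gives a solution $v$, depending on $\kappa$, of
$$
v_t-\dv(aA(\nabla v))=\dv A(F_0)\quad\text{in }(\Omega\cap B_3)\times(-9,9)
$$
with $v=g_\kappa$ on the parabolic boundary. Extended by zero outside $\Omega$, it is a local solution in $Q_3$. By Lemma \ref{dg}(2), $|v|\le4\mu$, so Proposition \ref{prop1} applies to $v$.

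We subtract the systems for $g_\kappa$ and $v$ and test with the bounded function $g_\kappa-v$. The time term is nonnegative, so
$$
\int_{Q_3}\big(H_\kappa-aA(\nabla v)-A(F_0)\big):\nabla(g_\kappa-v)\le6\mu\int_{Q_4}|f|.
$$
By Young's inequality, $\nabla v$ is bounded in $L^p(Q_3)$ uniformly in $\kappa$. We may therefore replace $H_\kappa$ and $g_\kappa$ by $H$ and $g$, with an error $o(1)$ as $\kappa\to0$. This gives
$$
c_a\int_{Q_3}\D(\nabla g,\nabla v)\le\int_{Q_3}|E||\nabla g-\nabla v|+\int_{Q_4}|f|+o(1).
$$
By \eqref{alg1} with $\vartheta=1$, Young's inequality and \eqref{err},
\begin{equation}\label{comp}
\int_{Q_3}\D(\nabla g,\nabla v)\le C\eps X+C(\eps)Z+o(1).
\end{equation}
Finally we use \eqref{alg2}, then Proposition \ref{prop1}, and then \eqref{alg2} again:
\begin{align*}
\int_{Q_1\cap\{|\nabla g|>2\Lambda\}}|\nabla g|^p&\le2^p\eps\int_{Q_2\cap\{|\nabla v|>1/2\}}|\nabla v|^p+C\int_{Q_3}\D(\nabla g,\nabla v)\\
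&\le4^p\eps\int_{Q_2\cap\{|\nabla g|>1/4\}}|\nabla g|^p+C\int_{Q_3}\D(\nabla g,\nabla v).
\end{align*}
Replacing $g$ by $u$ in the two integrals over level sets of $|\nabla g|$ costs at most $CZ$. We insert \eqref{comp} and let $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0}]
The case $q=p$ is Lemma \ref{energy} with $\psi=1$, so let $q>p$. Put
\begin{equation}\label{defG}
G=\Big(|F|^p+\frac{|u|^p}{R^p}+\frac{|u|^2}S\Big)^{1/p},\qquad Q^\tau=Q_{\tau R,\tau S}.
\end{equation}
Fix $1\le\tau<\tau'\le2$ and set $d=\tau'-\tau$. Let $\delta_0=\delta(\eps)$ be given by Proposition \ref{prop2}, with $\eps$ to be chosen. For $\lambda>0$ let
$$
\rho=\frac d{16}\min\{R,(\lambda^{p-2}S)^{1/2}\},\qquad k=\mu\lambda\rho.
$$
Cover $Q^\tau$ by cylinders $Q_{\rho,\lambda^{2-p}\rho^2}(z_i)$, $z_i\in Q^\tau$, so that the cylinders $Q_{4\rho,16\lambda^{2-p}\rho^2}(z_i)$ have overlap bounded in terms of $n$. The latter lie in $Q^{\tau+d/2}$. We apply Proposition \ref{prop2} on each of them, using \eqref{scale}, and sum:
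\begin{align*}
\int_{Q^\tau\cap\{|\nabla u|>2\Lambda\lambda\}}|\nabla u|^p&\le C\eps\int_{Q^{\tau'}\cap\{|\nabla u|>\lambda/4\}}|\nabla u|^p+C(\eps)\int_{Q^2\cap\{|F|>\delta_0\lambda\}}|F|^p\\
&\quad+C(\eps)\int_{Q^{\tau+d/2}\cap\{|u|>k\}}(|\nabla u|^p+|F|^p).
\end{align*}
To bound the last integral, use Lemma \ref{energy} with a cutoff between $Q^{\tau+d/2}$ and $Q^{\tau'}$, and with $\psi$ rising linearly from $0$ to $1$ on $[k/2,k]$. This shows that it is at most $Cd^{-p}\int_{Q^2\cap\{|u|>k/2\}}G^p$. If $|u|>k/2$, then $|u|/R>cd\lambda$ or $|u|^2/S>cd^2\lambda^p$. In both cases $G>cd^2\lambda$. Hence, for every $\lambda>0$,
\begin{equation}\label{good}
\int_{Q^\tau\cap\{|\nabla u|>2\Lambda\lambda\}}|\nabla u|^p\le C\eps\int_{Q^{\tau'}\cap\{|\nabla u|>\lambda/4\}}|\nabla u|^p+\frac{C(\eps)}{d^p}\int_{Q^2\cap\{G>c(\eps)d^2\lambda\}}G^p.
\end{equation}
For $\ell>0$ define the finite quantity
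\begin{equation}\label{defJ}
J(\tau)=\int_{Q^\tau}|\nabla u|^p\min\{|\nabla u|,\ell\}^{q-p}.
\end{equation}
Multiply \eqref{good} by $(q-p)\lambda^{q-p-1}$ and integrate over $0<\lambda<\ell/(2\Lambda)$. By Fubini's theorem,
$$
J(\tau)\le C\eps(8\Lambda)^{q-p}J(\tau')+\frac{C(\eps,q)}{(\tau'-\tau)^{2q}}\int_{Q^2}G^q.
$$
We choose $\eps=\eps(q)$ so that the first coefficient is at most $\frac12$. The standard iteration lemma \cite[Lemma 6.1]{Giu} gives $J(1)\le C(q)\int_{Q^2}G^q$. Letting $\ell\to\infty$ proves \eqref{local}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

It suffices to treat bounded $F$. Indeed, let $u_j$ solve \eqref{e1} with datum $F_j=F\one_{\{|F|\le j\}}$. The gradients $\nabla u_j$ are bounded in $L^p$, and testing with $u-u_j$ gives
$$
c_a\int_{\Omega_T}\D(\nabla u,\nabla u_j)\le\|A(F)-A(F_j)\|_{L^{p'}}\|\nabla u-\nabla u_j\|_{L^p}\to0.
$$
By \eqref{alg1}, $\nabla u_j\to\nabla u$ in $L^p$. So estimates for $u_j$ pass to $u$ by Fatou's lemma.

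We set $a=c_a$ and $F=0$ for $t\notin(0,T)$. We extend $u$ by zero for $t<0$ and continue it as a solution for $t>T$. Then $u$ is a local solution in every cylinder. The next lemma needs only \eqref{cona} and the boundedness of $\Omega$ and $F$.

\begin{lemma}\label{lower}
For $p\le s<\infty$ we have $\|u\|_{L^s(\Omega\times\R)}\le C(s)\diam\Omega\,\|F\|_{L^s(\Omega_T)}$. For $q>\max\{1,p-1\}$,
\begin{equation}\label{vanish}
\lim_{S\to\infty}S^{-q/p}\int_{\Omega\times(-2S,2S)}|u|^{2q/p}=0.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{energy} with $\zeta\equiv1$ and $\psi(\tau)^{p'}=(\eps+\min\{\tau,\ell\})^{s-p}$. Since $\tau\psi'\le C\psi$, we get $\int\psi^{p'}|\nabla u|^p\le C\int\psi^{p'}|F|^p$, with integrals over $\Omega\times\R$. We apply Poincar\'e's inequality to $\psi^{p'/p}|u|$ and let $\eps\to0$. With $U=\min\{|u|,\ell\}$, this gives
$$
\int U^s\le C(\diam\Omega)^p\int U^{s-p}|F|^p<\infty.
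$$
The first claim follows by H\"older's inequality and $\ell\to\infty$.

If $2q/p\ge p$, then \eqref{vanish} follows at once. Otherwise, since $u\in L^p(\Omega\times\R)$, H\"older's inequality bounds the expression in \eqref{vanish} by a multiple of $S^{1-q(p+2)/p^2}$. This tends to zero because $\frac{p^2}{p+2}\le\max\{1,p-1\}<q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Cover $\Omega$ by balls of radius $R_0$ whose doubles have overlap bounded in terms of $n$. Summing \eqref{local} over these balls gives, for $S>T$,
$$
\int_{\Omega_T}|\nabla u|^q\le C\int_{\Omega\times(-2S,2S)}\Big(|F|^q+\frac{|u|^q}{R_0^q}+\frac{|u|^{2q/p}}{S^{q/p}}\Big).
$$
We let $S\to\infty$ and use Lemma \ref{lower}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

We first show that the critical integrability of $u$ improves itself. Here $\Omega$ is arbitrary and $a$ satisfies only \eqref{cona}. For the homogeneous scalar model equation with $p=\frac{2n}{n+2}$, local boundedness is known; see the discussion in \cite[Section 1]{BDGL}.

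\begin{lemma}\label{crit}
Let $1<p\le\frac{2n}{n+2}$, $r=\frac{n(2-p)}p$ and $q>\frac{n(2-p)}2$. If $u\in L^r(Q_{2\rho})$ is a local solution in $Q_{2\rho}$ and $F\in L^q(Q_{2\rho})$, then $u\in L^{2q/p}(Q_\rho)$.
\end{lemma}

\begin{proof}
Note that $r\ge2$ and $\beta:=\frac{2q}p-r>0$. For $k\ge1$ and $\Gamma\ge8$ to be chosen, put
$$
k_j=k\Gamma^j,\qquad\rho_j=(1+2^{-j})\rho,\qquad Y_j=\int_{Q_{\rho_j}\cap\{|u|>k_j\}}|u|^r.
$$
In this proof constants may depend on $\rho$, $q$ and $\|F\|_{L^q}$, but not on $j,k,\Gamma$. Distinguishing the cases $|F|^p\le|u|^2$ and $|F|^p>|u|^2$, we see that
$$
|u|^{r-2}|F|^p\le|u|^r+k_j^{-\beta}|F|^q\qquad\text{on }\{|u|>k_j\}.
$$
On this set we also have $|u|^{r-2+p}\le|u|^r$. Let $\zeta$ be a cutoff between $Q_{\rho_{j+1}}$ and $Q_{\rho_j}$, and let $\chi$ rise linearly from $0$ to $1$ on $[k_j,2k_j]$. We apply Lemma \ref{energy} with $\psi(\tau)=\chi(\tau)\min\{\tau,\ell\}^{(r-2)/p'}$ and let $\ell\to\infty$:
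$$
\sup_t\int_{\{|u|>4k_j\}}\zeta^p|u|^r\,dx+\int_{\{|u|>4k_j\}}\zeta^p|u|^{r-2}|\nabla u|^p\le C4^j(Y_j+k_j^{-\beta}).
$$
Let $p^*=\frac{np}{n-p}$. The choice of $r$ means that $\frac r{p^*}=\frac{r-2+p}p$. Hence, for $f=\zeta(|u|-4k_j)_+^{r/p^*}$, both $\sup_t\int f^{p^*}dx$ and $\int|\nabla f|^p$ are at most $C4^j(Y_j+k_j^{-\beta})$. Since $k_{j+1}\ge8k_j$, Sobolev's inequality on each time slice gives
$$
Y_{j+1}\le C\int f^{p^*}\le C\Big(\sup_t\int f^{p^*}dx\Big)^{\frac pn}\int|\nabla f|^p\le C_1\,16^j(Y_j+k_j^{-\beta})^{1+\frac pn}.
$$
Fix $\Gamma\ge8$ with $\Gamma^{\beta p/n}\ge32$. Then $Z_j=\Gamma^{\beta j}Y_j$ satisfies
$$
Z_{j+1}\le C_1\Gamma^\beta2^{-j}(Z_j+k^{-\beta})^{1+\frac pn}.
$$
Choose $\eta>0$ with $C_1\Gamma^\beta(2\eta)^{1+p/n}\le\eta$. Since $u\in L^r$, we can then choose $k$ so large that $Z_0\le\eta$ and $k^{-\beta}\le\eta$. By induction $Z_{j+1}\le2^{-j}\eta$. Therefore
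$$
\int_{Q_\rho\cap\{|u|>k\}}|u|^{r+\beta}\le\sum_{j\ge0}k_{j+1}^\beta Y_j=(k\Gamma)^\beta\sum_{j\ge0}Z_j<\infty,
$$
which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(1) We have $u\in L^{2q/p}_{loc}$, either by assumption or by Lemma \ref{crit}. Since $p<2$, the right-hand side of \eqref{local} is finite on every small cylinder compactly contained in $Q_{2R,2S}$. So Theorem \ref{thm0} gives the claim.

(2) We may assume $p<q\le\frac{n(2-p)}2$, because the example for $q=\frac{n(2-p)}2$ also serves for larger $q$. Then $r=2q/p>2$ and $q<n$. Put
$$
\lambda_j=2^j,\qquad\rho_j=\lambda_j^{-\frac{2-p}2},\qquad h_j=\lambda_j\rho_j=\lambda_j^{p/2}.
$$
Since $\lambda_j^{-q}\rho_j^{-n}\ge1$, there are positive integers $M_j$ with
$$
j\lambda_j^{-q}\le(M_j\rho_j)^n\le2^nj\lambda_j^{-q}.
$$
Divide the unit cube $D$ into $M_j^n$ equal cubes. For $j\ge j_0$ each of them contains the concentric ball of radius $\rho_j$. Let $E_j$ be the union of these balls, and let $u_0=\sum_{j\ge j_0}h_j\one_{E_j}$. We have $\|h_j\one_{E_j}\|_{L^s}\le Cj^{1/s}\lambda_j^{p/2-q/s}$, so $u_0\in L^s$ for $1\le s<r$.

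Let $u$ solve the equation in a ball containing $\overline D$, with zero lateral values and initial value $u_0\in L^2$. Then $u\ge0$ and $\|u(t)\|_{L^s}\le\|u_0\|_{L^s}$ for $2\le s<r$.

Let $w$ be the solution in $B_1\times(0,\infty)$ with zero lateral values and initial value $1$. By continuity in $L^2$, there is $t_*>0$ such that $(w(t))_{B_1}\ge\frac12$ for $t\le t_*$. Since $h_j^{2-p}=\rho_j^{-p}$, the functions $h_jw((x-y)/\rho_j,t)$ are also solutions. By the comparison principle, the mean of $u(t)$ on each ball of $E_j$ is at least $h_j/2$ for $t\le t_*$.

Fix $t\le t_*$ with $u(t)\in W^{1,p}$. For large $j$, at least half of the $M_j^n$ cubes $D'$ satisfy $(u(t))_{D'}\le2\|u_0\|_{L^2}\le h_j/4$. On each of these, the Sobolev--Poincar\'e inequality gives
$$
\int_{D'}|\nabla u(t)|^q\,dx\ge c\Big(\int_{D'}|u(t)-(u(t))_{D'}|^{\frac{nq}{n-q}}dx\Big)^{\frac{n-q}n}\ge ch_j^q\rho_j^{n-q}=c\lambda_j^q\rho_j^n.
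$$
Summing, we get $\int_D|\nabla u(t)|^q\,dx\ge cj$ for all large $j$. So this integral is infinite for almost every $t<t_*$.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

Let $\mathbf Mh(z)$ be the supremum of $\fint_Q|h|$ over all cylinders $Q=Q_\rho(z')$ containing $z$. We recall the weak type estimate
\begin{equation}\label{weak}
|\{\mathbf Mh>1\}|\le C\int_{\{|h|>1/2\}}|h|.
\end{equation}
The next lemma is a form of the Lipschitz truncation of \cite{KL2,DSSV}. Its proof uses Poincar\'e's inequality only in $L^1$, which is why no restriction on $p$ appears.

\begin{lemma}\label{trunc}
Assume \eqref{thick}. Let $v\in L^2\cap L^p(\R;W_0^{1,p}(\Omega))$, $H\in L^{p'}$, $f\in L^{p'}+L^2$ and $h\in L^1$ have compact support in $\R^{n+1}$. Suppose that
$$
v_t=\dv H+f\quad\text{in }\Omega\times\R,\qquad|v|+|\nabla v|+|H|+|f|\le h.
$$
Put $O=\{\mathbf Mh>1\}$ and $e=H:\nabla v-f\cdot v$. Then
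$$
\Big|\int_Oe\,\Big|=\Big|\int_{O^c}e\,\Big|\le C(\gamma)|O|.
$$
\end{lemma}

\begin{proof}
\emph{Step 1.} Mollify all four functions in time, and put $O_\kappa=O\cup\{\mathbf M(h_\kappa-h)>1\}$. Then $\mathbf Mh_\kappa\le2$ outside $O_\kappa$ and $|O_\kappa\setminus O|\to0$. Moreover $H_\kappa:\nabla v_\kappa-f_\kappa\cdot v_\kappa\to e$ in $L^1$. So we may assume that the functions are time mollifications, and that $O$ is a bounded open set with $\mathbf Mh\le2$ on $O^c$. Now $v_t\in L^2$, and on each time slice the system can be tested with functions in $W_0^{1,p}(\Omega)\cap L^2$. Testing with $v$ gives $\int e=0$. It remains to estimate $\int_Oe$.

\emph{Step 2.} Take a Whitney covering of $O$ by cylinders $Q_i=Q_{r_i}(z_i)$, where $z_i=(x_i,t_i)$ and $r_i=\frac1{16}\dist(z_i,O^c)$. It has bounded overlap, it is locally finite in $O$, and intersecting cylinders have comparable radii. Let $\phi_i\in C_c^\infty(Q_i)$ be a partition of unity on $O$ with $r_i|\nabla\phi_i|+r_i^2|\partial_t\phi_i|\le C$. For $\rho\ge r_i$ the cylinder $Q_{17\rho}(z_i)$ meets $O^c$, so
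\begin{equation}\label{meanh}
\fint_{Q_\rho(z_i)}h\le C\quad\text{for }\rho\ge r_i,\qquad\text{and hence}\qquad\int_Oh\le C|O|.
\end{equation}
Put $c_i=(v)_{Q_i}$ if $B_{r_i}(x_i)\subset\Omega$, and $c_i=0$ otherwise. Then $|c_i|\le C$. We claim that
\begin{equation}\label{poin}
\fint_{Q_\rho(z_i)}|v-c_i|\le C\rho\qquad\text{for }\rho\ge r_i.
\end{equation}
If $\rho\ge1$, then $\fint_{Q_\rho(z_i)}|v|\le C\rho$ by \eqref{meanh}. The same bound holds if $B_\rho(x_i)\not\subset\Omega$: by \eqref{thick}, $v(\cdot,t)$ then vanishes on a fixed portion of $B_{2\rho}(x_i)$, and Poincar\'e's inequality applies on each slice. In the remaining case we test the system with a bump function on $B_\rho(x_i)$. The corresponding weighted mean of $v(\cdot,t)$ varies by at most $C\fint_{Q_\rho(z_i)}(\rho|H|+\rho^2|f|)\le C\rho$, and we again use Poincar\'e's inequality on slices. In all cases the mean oscillation of $v$ on $Q_\rho(z_i)$ is at most $C\rho$. Also $|c_i-(v)_{Q_i}|\le Cr_i$. Summing over dyadic radii between $r_i$ and $\rho$ proves \eqref{poin}.

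\emph{Step 3.} Let $V=\sum_i\phi_ic_i$ on $O$, and let $\varphi=\one_O(v-V)=\sum_i\phi_i(v-c_i)$. By \eqref{poin}, $|c_i-c_j|\le Cr_i$ whenever $Q_i$ meets $Q_j$. Hence on $Q_i$
$$
|V|+|\nabla V|\le C,\qquad|V_t|\le C/r_i,\qquad\fint_{Q_i}|\varphi|\le Cr_i.
$$
In particular $\int_O|V_t||\varphi|\le C|O|$. The series for $\varphi$ converges in $L^1(\R;W^{1,1}(\R^n))$, since its $i$-th term has norm at most $C|Q_i|$. Thus $\nabla\varphi=\one_O\nabla(v-V)\in L^p$ and $\varphi\in L^p\cap L^2$. Moreover, $\varphi=0$ a.e.\ outside $\Omega\times\R$. By \eqref{thick} and Poincar\'e's inequality, $|\varphi|/\dist(x,\partial\Omega)$ is bounded by a multiple of the spatial maximal function of $|\nabla\varphi|$. It follows that $\varphi\in L^p(\R;W_0^{1,p}(\Omega))$. Testing with $\varphi$ gives
$$
\int_Oe=\int_O\big(H:\nabla V-f\cdot V-V_t\cdot\varphi\big)-\frac12\int_O\partial_t|\varphi|^2.
$$
The first integral on the right is at most $C|O|$ in absolute value. We show that the second one vanishes. Its integrand $2(v_t-V_t)\cdot\varphi$ belongs to $L^1(O)$.

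Since $v$ is a time mollification, $x\mapsto v(x,\cdot)$ is an integrable map with values in $C_0(\R)$. Let $x$ be a Lebesgue point of this map. Then $(x,t)$ is a Lebesgue point of $v$, with respect to the cylinders $Q_\rho$, for every $t$. Let $t_*$ be an endpoint of a component of $\{t:(x,t)\in O\}$, and put $z_*=(x,t_*)\notin O$. If $(x,t)\in Q_i$ and $\rho=2|t-t_*|^{1/2}$, then $\rho\ge r_i$ and $Q_\rho(z_i)\subset Q_{2\rho}(z_*)$. By \eqref{poin},
$$
|c_i-v(z_*)|\le C\rho+C\fint_{Q_{2\rho}(z_*)}|v-v(z_*)|,
$$
and the right-hand side tends to zero as $t\to t_*$. So $\varphi(x,\cdot)$ tends to zero at both ends of each component. By Fubini's theorem, $\int_O\partial_t|\varphi|^2=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Write the system as $u_t=\dv\sigma$ with $\sigma=\mathcal A(x,t,u,\nabla u)+A(F)$, extended by zero outside $\Omega$. We use the notation \eqref{defG}. For $1\le\tau<\tau'\le2$ and $d=\tau'-\tau$, put
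$$
m=\max\{1,p-1\}<p,\qquad G_d=d^{-2}G\,\one_{Q^{\tau'}},\qquad U=\max\{|\nabla u|\one_{Q^{\tau'}},G_d\}.
$$

\emph{Step 1.} We claim that for all $\lambda>0$, with $c$ and $C$ independent of $d$,
\begin{align}
\int_{Q^\tau\cap\{|\nabla u|>\lambda\}}|\nabla u|^p&\le C\lambda^{p-m}\int_{\{U>c\lambda\}}U^m+C\int_{\{G_d>\lambda\}}G_d^p,\label{up}\\
\int_{Q^\tau\cap\{|\nabla u|\le\lambda\}}|\nabla u|^p&\le C\lambda^{p-m}\int_{\{U>c\lambda\}}U^m+C\int_{\{G_d\le\lambda\}}G_d^p.\label{down}
\end{align}
The scaling \eqref{scale} replaces $(R,S)$ by $(R/\rho,\lambda^{p-2}S/\rho^2)$ and divides $G$ by $\lambda$. So we may assume that $\lambda=1$ and $d\min\{R,S^{1/2}\}=1$. Then, on $Q^{\tau'}$,
$$
|u|\le G_d+G_d^{p/2}\le2(U+U^{p-1}).
$$
Let $\eta$ be a cutoff between $Q^\tau$ and $Q^{\tau'}$, with $|\nabla\eta|\le\frac C{dR}\le C$ and $|\eta_t|\le\frac C{dS}\le C$. Put $\zeta=\eta^p$. For a suitable $C_1\ge1$, Lemma \ref{trunc} applies to
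$$
v=\zeta u,\qquad H=\zeta\sigma,\qquad f=\zeta_tu-\sigma\nabla\zeta,\qquad h=C_1(U+U^{p-1}).
$$
By \eqref{weak}, $|O|\le C\int_{\{U>c\}}U^m$. Since $\zeta^{2-p}|\nabla\zeta|^p\le C|\nabla\eta|^p$, Young's inequality gives
$$
e=\zeta^2\sigma:\nabla u+2\zeta\sigma:(u\otimes\nabla\zeta)-\zeta\zeta_t|u|^2\ge\frac{c_a}2\zeta^2|\nabla u|^p-CG_d^p.
$$
Therefore
$$
\int_{Q^\tau\cap O}|\nabla u|^p\le C|O|+C\int_OG_d^p,\qquad\int_{Q^\tau\setminus O}|\nabla u|^p\le C|O|+C\int_{O^c}G_d^p.
$$
We have $U\le1$ a.e.\ on $O^c$. The parts of $O$ where $G_d\le1$ or $|\nabla u|\le1$ contribute at most $|O|$ to the integrals of $G_d^p$ and $|\nabla u|^p$, respectively. This proves \eqref{up} and \eqref{down}.

\emph{Step 2.} Let $0<|q-p|\le\frac{p-m}2$. If $q>p$, define $J$ by \eqref{defJ}, multiply \eqref{up} by $(q-p)\lambda^{q-p-1}$ and integrate over $(0,\ell)$. Here we use that $s^m\min\{s,\ell\}^{q-m}\le s^p\min\{s,\ell\}^{q-p}$ for $s\ge0$. If $q<p$, put $J(\tau)=\int_{Q^\tau}|\nabla u|^q$, multiply \eqref{down} by $(p-q)\lambda^{q-p-1}$ and integrate over $(0,\infty)$. In both cases $J$ is finite, and Fubini's theorem gives
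$$
J(\tau)\le C\,\frac{|q-p|}{q-m}\,J(\tau')+\frac C{(\tau'-\tau)^{2q}}\int_{Q^2}G^q,
$$
with $C$ independent of $q$. Choose $\eps_0$ so that the first coefficient is at most $\frac12$ for $|q-p|\le\eps_0$. The iteration lemma, followed by $\ell\to\infty$ if $q>p$, yields \eqref{local}. For $q=p$, \eqref{local} is the usual Caccioppoli inequality.

\emph{Step 3.} For the global estimate, reduce to bounded $F$ and extend $u$ as in Section 3. In \eqref{local} let first $R\to\infty$ and then $S\to\infty$. By Lemma \ref{lower}, both terms containing $u$ tend to zero, and we are left with $\|\nabla u\|_{L^q(\Omega_T)}\le C\|F\|_{L^q(\Omega_T)}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} E. Acerbi, G. Mingione, Gradient estimates for a class of parabolic systems, Duke Math. J. 136 (2007), 285--320.
\bibitem{ABDM} P. Andrade, V. B\"ogelein, F. Duzaar, K. Moring, Calder\'on--Zygmund estimates for parabolic $p$-Laplacian systems with non-divergence form right-hand sides, arXiv:2604.21727.
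\bibitem{Bo} V. B\"ogelein, Global Calder\'on--Zygmund theory for nonlinear parabolic systems, Calc. Var. Partial Differential Equations 51 (2014).
\bibitem{BDGL} V. B\"ogelein, F. Duzaar, U. Gianazza, N. Liao, Regularity theory for sub-critical $p$-parabolic systems with measurable coefficients, arXiv:2601.08466.
\bibitem{BDGLS} V. B\"ogelein, F. Duzaar, U. Gianazza, N. Liao, C. Scheven, Schauder estimates for parabolic $p$-Laplace systems, arXiv:2507.15722.
\bibitem{BK} S.-S. Byun, W. Kim, Global Calder\'on--Zygmund estimate for $p$-Laplacian parabolic system, Math. Ann. 383 (2022).
\bibitem{BOR} S.-S. Byun, J. Ok, S. Ryu, Global gradient estimates for general nonlinear parabolic equations in nonsmooth domains, J. Differential Equations 254 (2013).
\bibitem{BW} S.-S. Byun, L. Wang, Elliptic equations with BMO coefficients in Reifenberg domains, Comm. Pure Appl. Math. 57 (2004).
\bibitem{CP} L. Caffarelli, I. Peral, On $W^{1,p}$ estimates for elliptic equations in divergence form, Comm. Pure Appl. Math. 51 (1998).
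\bibitem{CNZ} K. Chen, Q.-H. Nguyen, N. Zhao, Global Calder\'on--Zygmund theory for parabolic $p$-Laplacian system: the case $1<p\le\frac{2n}{n+2}$, arXiv:2109.02595.
\bibitem{Choe} H. J. Choe, H\"older regularity for the gradient of solutions of certain singular parabolic systems, Comm. Partial Differential Equations 16 (1991).
\bibitem{CT} M. Colombo, R. Tione, Non-classical solutions of the $p$-Laplace equation, arXiv:2201.07484.
\bibitem{DB} E. DiBenedetto, Degenerate Parabolic Equations, Springer, 1993.
\bibitem{DM} E. DiBenedetto, J. Manfredi, On the higher integrability of the gradient of weak solutions of certain degenerate elliptic systems, Amer. J. Math. 115 (1993).
\bibitem{DSSV} L. Diening, S. Schwarzacher, B. Stroffolini, A. Verde, Parabolic Lipschitz truncation and caloric approximation, Calc. Var. Partial Differential Equations 56 (2017).
\bibitem{Giu} E. Giusti, Direct Methods in the Calculus of Variations, World Scientific, 2003.
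\bibitem{Iwa} T. Iwaniec, Projections onto gradient fields and $L^p$-estimates for degenerated elliptic operators, Studia Math. 75 (1983).
\bibitem{KL1} J. Kinnunen, J. L. Lewis, Higher integrability for parabolic systems of $p$-Laplacian type, Duke Math. J. 102 (2000).
\bibitem{KL2} J. Kinnunen, J. L. Lewis, Very weak solutions of parabolic systems of $p$-Laplacian type, Ark. Mat. 40 (2002).
\bibitem{Le} J. L. Lewis, On very weak solutions of certain elliptic systems, Comm. Partial Differential Equations 18 (1993).
\bibitem{Schi} S. Schiffer, Higher integrability of solutions to elliptic equations under additional sign constraints, arXiv:2601.12100.
\bibitem{Sch} A. Schikorra, Failure of $L^r$-Calder\'on--Zygmund estimates for the $p$-Laplace equation for small $r$, arXiv:2408.03546.
\end{thebibliography}
\end{document}
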